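\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\px}{\partial_x}
\newcommand{\py}{\partial_y}
\newcommand{\pt}{\partial_t}
\newcommand{\ini}{{\rm in}}
\newcommand{\rL}{{\rm L}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

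\title[Sharp temperature threshold of Couette flow]{The sharp temperature threshold of Couette flow for Boussinesq equations in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Sobolev threshold exponent for temperature perturbations of the Couette flow $(y,0)$ under the 2D Boussinesq system in $\R^2$. For every fixed Prandtl number different from one, it is exactly $\frac23$. Vorticity perturbations of size $c\nu^{1/3}$ together with temperature perturbations of size $c\nu^{2/3}|\log\nu|^{1/2}$ are stable, whatever the Prandtl number. If the viscosity and the thermal diffusivity differ, there are temperature perturbations of size $\nu^{2/3}|\log\nu|^{5}$ in every Sobolev space that leave the laminar regime and violate the inviscid damping estimate by a factor $\nu^{-1/3}$, up to logarithms.

The instability is an echo cascade whose kernel is proportional to the difference of the two diffusivities. When they are equal the kernel vanishes, and we prove stability for data of size $c\nu^{1/2}$.
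\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Couette flow $(y,0)$, with constant temperature, as a solution of the Boussinesq equations in $\R^2$:
\[
\left\{\begin{array}{l}
\pt v-\nu\Delta v+v\cdot\nabla v+\nabla P=\Theta e_2,\qquad \operatorname{div}v=0,\\
\pt\Theta-\mu\Delta\Theta+v\cdot\nabla\Theta=0.
\end{array}\right.
\]
The viscosity $\nu$ is small. The ratio $\kappa=\mu/\nu\in(0,\infty)$, which is the inverse Prandtl number, is fixed. Let $u=v-(y,0)$, let $\theta$ be the deviation of $\Theta$ from the constant, and let $\omega=\px u^2-\py u^1$. Then
\begin{equation}\label{eq:main}
\left\{\begin{array}{l}
\pt\omega-\nu\Delta\omega+y\px\omega+u\cdot\nabla\omega=\px\theta,\\
\pt\theta-\mu\Delta\theta+y\px\theta+u\cdot\nabla\theta=0,\\
u=(-\py,\px)\Delta^{-1}\omega,\qquad(\omega,\theta)|_{t=0}=(\omega_\ini,\theta_\ini).
\end{array}\right.
\end{equation}
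The transition threshold problem \cite{BGM} asks for the smallest exponents $(\alpha,\beta)$ such that data with $\|\omega_\ini\|\ll\nu^\alpha$ and $\|\theta_\ini\|\ll\nu^\beta$ keep the enhanced dissipation and the inviscid damping of the linearized flow.

On $\mathbb T\times\R$, stability was proved with $(\alpha,\beta)=(\frac12,\frac{11}{12})$ by Deng--Wu--Zhang \cite{DWZ}, with $(\frac13,\frac56)$ by Zhang--Zi \cite{ZZ}, and with $(\frac13,\frac23)$ by Niu--Zhao \cite{NZ}. On $\R\times[-1,1]$ with Navier-slip walls and $\nu=\mu$, Chen--Jin--Li--Miao \cite{CJLM} recently obtained $(\frac13,\frac23+)$. In the whole plane, Chen--Wang--Yang \cite{CWY} proved stability for $\nu=\mu$ under the conditions
\begin{align*}
\|\br{D}^6\br{\tfrac1{D_x}}^4\omega_\ini\|_{L^1\cap L^2}&\le\nu^{\frac13+\delta},\\
\|\br{D}^6\br{\tfrac1{D_x}}^4\br{D_x}\theta_\ini\|_{L^1\cap L^2}&\le\nu^{\frac23+2\delta},
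\end{align*}
and left the case $\delta=0$ open.

All of these are sufficient conditions. The exponent $\frac23$ appears because buoyancy turns a temperature of size $\nu^{2/3}$ into a vorticity of size $\nu^{1/3}$, and Niu--Zhao suggested on this ground that it should be optimal. To our knowledge no matching instability has been proved. We prove one here for all $\nu\neq\mu$, and we show that the argument for optimality breaks down when $\nu=\mu$.

Put $L=\log(1/\nu)$, $\lambda(k)=\min\{1,|k|^{2/3}\}$ and $\|f\|_{Y^m}=\sup_p\br p^m|\hat f(p)|$. The last norm is bounded by $\|\br D^mf\|_{L^1}$. We measure the data by
\[
\e_\omega=\|\br{\tfrac1{D_x}}\omega_\ini\|_{Y^{15}},\qquad\e_\theta=\|\theta_\ini\|_{Y^{15}},\qquad\e=\e_\omega+\nu^{-\frac13}\e_\theta,
\]
and the solution by
\begin{align*}
\cE_t(\omega,\theta)={}&\big\|e^{\nu^{1/3}\lambda(D_x)t}\br{D_x}\br{D_y+tD_x}\big(\omega,\ \nu^{-\frac13}\br{D_x}^{\frac13}\theta\big)(t)\big\|_{L^2}\\
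&+\br t^2\|\px u^2(t)\|_{L^\infty}.
\end{align*}
The first term expresses enhanced dissipation and regularity of the profile, and the second expresses inviscid damping. If $\e<\infty$, then $u_\ini,\theta_\ini\in H^{13}$, and the usual energy estimates give a unique global solution of \eqref{eq:main}. The solution $(\omega^\rL,\theta^\rL)$ of the linearized system with the same data satisfies $\cE_t\lesssim\e$.

Our main results are the following.

\begin{Thm}[Stability]\label{thm:stab}
Let $\kappa>0$. There are $c,\nu_0,C>0$, depending only on $\kappa$, such that if $\nu\le\nu_0$ and
\[
\e_\omega\le c\nu^{\frac13},\qquad\e_\theta\le c\nu^{\frac23}L^{\frac12},
\]
then for all $t\ge0$
\begin{equation}\label{eq:laminar}
\cE_t(\omega,\theta)\le C\e,
\end{equation}
and moreover $\cE_t(\omega-\omega^\rL,\theta-\theta^\rL)\le C\nu^{\frac1{10}}\e$.
\end{Thm}

\begin{Thm}[Instability]\label{thm:inst}
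Let $\kappa\ne1$. There is an absolute constant $C_0$, and for every sufficiently small $\nu$ there are a time $t_\nu\le\nu^{-1/3}$ and a real Schwartz function $\theta_\ini$, with the following properties.
\begin{enumerate}
\item For every $m\ge0$ and $\nu\le\nu_0(m,\kappa)$,
\[
\|\br{x,y}^m\br D^m\br{\tfrac1{D_x}}^m\theta_\ini\|_{L^2}\le\nu^{\frac23}L^5.
\]
\item At time $t_\nu$, the solution of \eqref{eq:main} with data $(0,\theta_\ini)$ satisfies
\begin{gather*}
\|\px^m(\omega-\omega^\rL)\|_{L^2}\ge\nu^{\frac13}L^{m-C_0}\qquad(m=0,1,2,\dots),\\
\|(\py+t_\nu\px)\omega\|_{L^2}\ge L^{-C_0},\qquad t_\nu^2\|\px u^2\|_{L^\infty}\ge L^{-C_0}.
\end{gather*}
\end{enumerate}
\end{Thm}

For these data $\e\le\nu^{1/3}L^5$, so each of the two terms of $\cE_t$ exceeds the bound \eqref{eq:laminar} by $\nu^{-1/3}$, up to logarithms. Hence, \emph{for $\kappa\neq1$, the estimate \eqref{eq:laminar} holds for all small $\nu$ and all data with $\e_\omega\le c\nu^{1/3}$ and $\e_\theta\le\nu^\beta$ if and only if $\beta\ge\frac23$.} No amount of Sobolev regularity, spatial decay or low frequency control lowers this exponent. The assumption $\kappa\ne1$ cannot be dropped:

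\begin{Thm}[Equal diffusivities]\label{thm:one}
If $\nu=\mu$, there is $c>0$ such that \eqref{eq:laminar} holds whenever $\nu$ is small and $\e_\omega+\e_\theta\le c\nu^{1/2}$.
\end{Thm}

\begin{Rem}
Theorem \ref{thm:stab} contains the endpoint $(\frac13,\frac23)$ and passes it by a power of $L$. For $\kappa\ne1$ the critical size of the temperature thus lies between $c\nu^{2/3}L^{1/2}$ and $\nu^{2/3}L^5$. We use more derivatives than \cite{CWY}, but only one power of $\br{1/D_x}$ on $\omega_\ini$ and none on $\theta_\ini$.
\end{Rem}

\begin{Rem}
The datum in Theorem \ref{thm:inst} is a small multiple of a fixed wave packet, plus a seed that is smaller than every power of $\nu$. Without the seed, the solution stays within $\nu^{1/3+1/10}$ of its linear evolution up to time $t_\nu$. With the seed, the deviation becomes as large as the linear vorticity itself, up to a power of $L$.
\end{Rem}

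\begin{Rem}
We do not determine the exact power of $L$, or the optimal exponent for $\kappa=1$. We also do not address the optimality of the vorticity exponent $\frac13$, which is a question about the Navier--Stokes equations.
\end{Rem}

\subsection{Related results on thresholds and echoes}
For $\theta=0$, system \eqref{eq:main} is the Navier--Stokes equation, for which the following stability results are known:
\begin{itemize}
\item on $\mathbb T\times\R$, $\alpha=0$ suffices in Gevrey classes \cite{BMV}, and $\alpha=\frac13$ suffices in Sobolev spaces \cite{MZ,WZ};
\item on $\R^2$, $\alpha=\frac12+$ suffices \cite{AB}, and so does $\alpha=\frac13+$ under low frequency assumptions \cite{LLZ}.
\end{itemize}
Echo cascades were identified as the main obstruction to damping in \cite{MV,BM}. They have been shown to produce growth
\begin{itemize}
\item for the Vlasov--Poisson equation \cite{B} and the Euler equation \cite{DM};
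\item for the Euler and the non-diffusive Boussinesq equations linearized at traveling waves \cite{DZ,Z};
\item for the Vlasov--Poisson--Landau equation, where Zhao--Zi \cite{ZhZi} recently proved that the exponent $\frac13$ is sharp, through inflation of high-order Sobolev norms.
\end{itemize}
From these works we take the idea of adding a high frequency seed to a low frequency wave, and of describing the echoes by a Volterra equation. For Theorem \ref{thm:stab} we follow \cite{WZ,LLZ,CWY} in subtracting the linear solution and splitting time at $\nu^{-1/6}$. The weight $\br{D_x}^{1/3}$ on the temperature goes back to \cite{DWZ}.

\subsection{The instability mechanism}
We describe the mechanism informally. In the frame of the shear, a disturbance with vertical frequency $\eta$ generates velocity at time $s$ mainly through its resonant mode $k=\eta/s$. This velocity acts on the underlying wave in two ways. It displaces the vorticity that buoyancy has created during $[0,s]$. It also displaces the temperature, which creates new vorticity during $[s,t]$.

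At the mode $k=\eta/t$ that resonates at the later time $t$, the two contributions have opposite signs and, without diffusion, equal size. With diffusion, their sum is the difference of the averages over $[0,s]$ and $[s,t]$ of a function that is monotone if $\mu\neq\nu$ and constant if $\mu=\nu$; see \eqref{eq:kernel}. For $\mu\neq\nu$ we can therefore make the echo kernel nonnegative, and find its growth rate by comparison arguments.

We then build a submultiplicative Fourier weight that follows this growth to within a constant factor. In the corresponding norm the whole nonlinear problem is solved by contraction, until the cascade is within a power of $L$ of the size of the wave. The same multilinear estimates, with another weight, give Theorem \ref{thm:stab}.

\subsection{Notations and outline}
\begin{itemize}
\item $h=\nu^{1/3}$, $T=\nu^{-1/3}$, $t_0=\nu^{-1/6}$, $w(t)=\min\{1,h\br t\}$, and $b(t)=\e_\omega\br t^{-1}+\e_\theta$.
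\item $f=\int\hat f(p)e^{i(kx+\eta y)}dp$ with $p=(k,\eta)$. We write $\xi=\eta-kt$ and $K=K_t(p)=(k,\xi)$.
\item In convolutions $p=p'+p''$, and $K'=(k',\xi')$ stands for $K_t(p')$.
\item Implicit constants may depend on $\kappa$, and $\nu$ is always sufficiently small.
\end{itemize}
Section \ref{sec:2} reduces Theorems \ref{thm:stab} and \ref{thm:inst} to four propositions. Section \ref{sec:3} collects the linear estimates. The propositions are proved in Sections \ref{sec:4}--\ref{sec:6}, and Theorem \ref{thm:one} is proved in Section \ref{sec:7}.

\section{The proof of the main theorems}\label{sec:2}

\subsection{Construction of the weighted norms}
Let $U=(f,g)=(\omega,\theta)(t,x+ty,y)$. Then \eqref{eq:main} becomes
\[
\pt\hat f+\nu|K|^2\hat f=ik\hat g+\hat B(f,f),\qquad\pt\hat g+\mu|K|^2\hat g=\hat B(f,g),
\]
where
\begin{equation}\label{eq:B}
\begin{gathered}
\hat B(f,g)(p)=\int\frac{\eta'k''-k'\eta''}{|K'|^2}\hat f(p')\hat g(p'')\,dp',\\
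\eta'k''-k'\eta''=\eta'k-k'\eta=\xi'k-k'\xi.
\end{gathered}
\end{equation}
Put
\begin{gather*}
\Phi(t,s,p)=\int_s^t|K_\tau(p)|^2d\tau,\qquad E(t,s,p)=e^{-\frac14\min\{\nu,\mu\}\Phi(t,s,p)},\\
m(t,s,p)=\int_s^te^{-\nu\Phi(t,\tau,p)-\mu\Phi(\tau,s,p)}d\tau.
\end{gather*}
The linear propagator $S(t,s)$ acts on $F=(F_1,F_2)$ by
\begin{equation}\label{eq:S}
\widehat{S(t,s)F}=\big(e^{-\nu\Phi}\hat F_1+ikm\hat F_2,\ e^{-\mu\Phi}\hat F_2\big).
\end{equation}
Let $U^\rL=(f^\rL,g^\rL)$ be a linear solution whose data have sizes $\e_\omega,\e_\theta$. On a time interval $I$ with left endpoint $t_1$, the remainder $R=(r,\vartheta)=U-U^\rL$ solves
\begin{equation}\label{eq:duh}
R=R_0+\cD B(f^\rL,U^\rL)+\cD B(f^\rL,R)+\cD B(r,U^\rL)+\cD B(r,R).
\end{equation}
Here $R_0=S(t,t_1)R(t_1)$ and $\cD F=\int_{t_1}^tS(t,s)F(s)ds$, and $B$ acts on each component of its second argument. We split the reaction term as $B(r,U^\rL)=B_1(R)+B_2(R)$, where $B_1$ and $B_2$ contain the parts $\eta'k''$ and $-k'\eta''$ of the numerator in \eqref{eq:B}.

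A weight $A(t,p)>0$ on $I\times\R^2$ is called \emph{admissible with constant $M$} if
\begin{itemize}
\item[(A1)] $A(t,p'+p'')\le Mw(t)A(t,p')A(t,p'')$;
\item[(A2)] $A(t,p)E(t,s,p)\lesssim A(s,p)$ for $s\le t$;
\item[(A3)] $w(t)A(t,0)\lesssim1$, and $A(t,p+p')\lesssim A(t,p)\br{\eta'}e^{h\lambda(k')t}$ for all $p$ and all $p'\in\operatorname{supp}\hat U^\rL$.
\end{itemize}
Given such a weight, we define
\begin{gather*}
[F](t,p)=A\br k^2\big(|\hat F_1|+T\br k^{\frac13}|\hat F_2|\big),\qquad F^*(\eta)=\sup_{t\in I,\,k\in\R}[F](t,k,\eta),\\
\|F\|=\|F^*\|_{L^1}+\|F^*\|_{L^2}.
\end{gather*}
The solutions that we construct in such norms have $\hat\omega,\hat u,\hat\theta\in L^\infty_{\rm loc}L^1$. Solutions are unique in this class, by Gronwall's lemma and the bound $|K_s|E\lesssim(\nu(t-s))^{-1/2}$. They therefore agree with the global solution of \eqref{eq:main}.

\subsection{Proof of Theorem \ref{thm:stab}}
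We need two propositions, proved in Sections \ref{sec:4} and \ref{sec:5}.

\begin{Prop}\label{prop:short}
If $\e_\omega\le h$, $\e_\theta\le h^2L^{1/2}$ and $R(0)=0$, then
\[
\|r(t)\|_{Y^5}+T\|\vartheta(t)\|_{Y^6}\le h^{\frac9{10}}\e\qquad(0\le t\le t_0).
\]
\end{Prop}

\begin{Prop}\label{prop:weighted}
Let $\e_\omega\le h$ and $\e_\theta\le h^2L^5$. Assume that either $t_1=t_0$, or $t_1=0$ and $\e_\omega=0$. If $A$ is admissible with constant $M$, then
\begin{align}
\|\cD B(f^\rL,U^\rL)\|&\le h^{\frac25}\e,\label{eq:source}\\
\|\cD B(f^\rL,R)\|+\|\cD B_2(R)\|&\le(CT\e_\omega+h^{\frac25})\|R\|,\label{eq:transport}\\
\|\cD B(r,\tilde R)\|&\le CMLT\|R\|\|\tilde R\|.\label{eq:quad}
\end{align}
Moreover,
\begin{equation}\label{eq:react}
[B_1(R)](s,p)\lesssim\frac{\e\br k^{1/3}}{\br{hs}^{3/2}}\int\frac{|\eta'|}{|K'|^2}\,\frac{[(r,0)](s,p')}{\br{\eta''}^{2}}\,dp'.
\end{equation}
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
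Let $\Lambda=cL^{1/2}$, with $c\le1$ and $\nu$ so small that $\Lambda\ge1$. Then $\e\le2\Lambda h$. On $I=[t_0,\infty)$ take
\[
A=\frac{\br\eta}{w(t)}e^{h\lambda(k)t-G(t)},\qquad G(t)=C_*\Lambda^2\int_0^th\br{hs}^{-\frac32}ds,
\]
where $C_*\ge1$ will be chosen. Since $\lambda$ is subadditive, \eqref{eq:lam} below shows that $A$ is admissible with $M=2e^{G(\infty)}$. The constants in (A2) and (A3) do not depend on $C_*$, and (A2) holds with the extra factor $e^{G(s)-G(t)}$ on its right side.

We combine \eqref{eq:react} with \eqref{eq:pi}, \eqref{eq:D} and \eqref{eq:t3}, taking $\gamma(s)=\e\br{hs}^{-3/2}e^{G(s)-G(t)}$. This gives
\[
\|\cD B_1(R)\|\lesssim\e T(C_*\Lambda^2)^{-\frac12}\|R\|\lesssim C_*^{-\frac12}\|R\|.
\]
Fix $C_*$ large and then $c$ small. The terms of \eqref{eq:duh} that are linear in $R$ then have norm at most $\frac12\|R\|$, and $M\le h^{-1/10}$.

By Proposition \ref{prop:short} and $w(t_0)\ge h^{1/2}$, we have $\|R_0\|\lesssim h^{2/5}\e$. Since $MLTh^{2/5}\e\to0$, equation \eqref{eq:duh} is a contraction on a ball of radius $Ch^{2/5}\e$. Removing the factor $e^{-G}$ costs at most $M$, so \eqref{eq:E} gives
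\[
\cE_t(\omega-\omega^\rL,\theta-\theta^\rL)\lesssim h^{\frac3{10}}\e\qquad(t\ge t_0).
\]
For $t\le t_0$ this follows directly from Proposition \ref{prop:short} and \eqref{eq:E}. The linear part is bounded by \eqref{eq:UL} and \eqref{eq:E}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:inst}}\label{sec:data}
Let $\kappa\neq1$ and $\varsigma=\sgn(\mu-\nu)$. We set
\[
n=L^{\frac98},\quad t_*=n^{-\frac23}T,\quad\eta_*=nt_*,\quad t_\nu=\tfrac{11}{10}t_*,\quad\sigma=n^{-60},\quad\delta=n^{-30},
\]
and
\[
a_0=\frac{4\eta_*}{\pi|\mu-\nu|t_*^6}=\frac{4n^{13/3}h^2}{\pi|\kappa-1|}.
\]
Note that $\nu t_*^3=n^{-2}$. Fix three smooth nonnegative functions:
\begin{itemize}
\item $\varphi$, supported in $[1,2]$, such that $\varpi(\ell)=\ell^4\varphi(\ell)$ has integral one;
\item $\chi$, even and supported in $[-1,1]$, with integral one;
\item $\varphi_0$, supported in $[\frac12,2]$ and equal to one on $[\frac34,\frac74]$.
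\end{itemize}
For $0<v\le1$ let $\beta(v)\ge0$ be defined by
\begin{equation}\label{eq:beta}
\int\varpi(\ell)e^{-\beta(v)\ell}d\ell=v^6,
\end{equation}
and let $\beta(v)=0$ for $v\ge1$. The function $\beta$ is Lipschitz on $[\frac{10}{11},\infty)$ and positive on $[\frac{10}{11},1)$. With a large constant $C_1$ to be fixed in Section \ref{sec:6}, put
\[
\Psi(t)=\int_{t_*/t}^\infty\big(n\beta(v)+C_1\mathbf 1_{v\le3}\big)dv,\qquad\Psi_\nu=\Psi(t_\nu)\approx n.
\]
The datum is $\theta_\ini=\theta_{\rm b}+\theta_{\rm s}$, where
\begin{align*}
\hat\theta_{\rm b}&=ia_0\varsigma\sgn(k)\varphi(|k|)\chi(\eta),\\
\hat\theta_{\rm s}&=-i\delta h^2e^{-\Psi_\nu}\sgn(k)\varphi_0(|k|/n)\chi(\eta-\sgn(k)\eta_*).
\end{align*}
Both functions are real, with Fourier support in $\{|k|\ge1\}$. Since $a_0\approx h^2L^{39/8}$ and $e^{-\Psi_\nu}$ is smaller than every power of $\nu$, part (1) of Theorem \ref{thm:inst} holds.

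We use \eqref{eq:duh} on $I=[0,t_\nu]$, with $U^\rL=S(t,0)(0,\theta_{\rm b})$ and $R_0=(r_0,\vartheta_0)=S(t,0)(0,\theta_{\rm s})$. In this subsection and in Section \ref{sec:6}, $\e$ refers to $U^\rL$, so that $\e T\approx n^{13/3}$. The weight depends only on $t$ and $j=|\eta|/\eta_*$. With $\bar j=\min\{j,1\}$ and $\tilde w(t)=\min\{1,2\br t/t_*\}$, it is given by
\begin{equation}\label{eq:A}
\begin{aligned}
\log A={}&(1-\bar j)\log\frac1{\tilde w(t)}+\bar j\big(\Psi_\nu-\Psi(t)\big)\\
&+2n\min\{1,n^2\dist(j,\mathbb Z)\}\frac{t_\nu-t}{t_*}.
\end{aligned}
\end{equation}
In particular $A(t_\nu,\cdot)=1$. Define the resonant set
\[
\cN=\{(t,k,\eta):\ \sigma T\le t\le t_\nu,\ |k|\le\sigma^{-1},\ |\eta-kt|\le\sigma^2T\}.
\]
For a function $\rho$ on $\cN$, let $\|\rho\|_\cN$ be the $L^1_\eta\cap L^2_\eta$ norm of $\sup_{t,k}\mathbf 1_\cN A\br k^2|\rho|$. Write $\cR R=\cD B(r,U^\rL)$. The next two propositions are proved in Section \ref{sec:6}.

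\begin{Prop}\label{prop:red}
The weight \eqref{eq:A} is admissible with $M=2n^{2/3}$, and $\|R_0\|\le n^3\delta h$. There is a linear operator $\cV$ with $\|\cV\rho\|_\cN\le(1-\frac1{2n})\|\rho\|_\cN$ such that
\[
\|\cR R\|\le n^5\|\hat r\|_\cN+n^{-15}\|R\|,\qquad\big\|\widehat{(\cR R)}_1-\cV\hat r\big\|_\cN\le n^{-15}\|R\|.
\]
\end{Prop}

\begin{Prop}\label{prop:growth}
The function $\rho=(1-\cV)^{-1}(\hat r_0|_\cN)$ is nonnegative, and
\[
\int_{|\eta-\eta_*|\le5n}\ \inf_{k:\,(t_\nu,k,\eta)\in\cN}\rho(t_\nu,k,\eta)\,d\eta\gtrsim\delta h.
\]
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm:inst}(2)]
\underline{\bf Step I: The linearized operator.}
Suppose that $R=F+\tau\cR R$ with $\tau\in[0,1]$. Proposition \ref{prop:red} gives
\[
\|\hat r\|_\cN\le2n(\|F\|+n^{-15}\|R\|),
\]
and then $\|R\|\le4n^6\|F\|$. By the method of continuity, $1-\cR$ is invertible and its inverse has norm at most $4n^6$.

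\underline{\bf Step II: The nonlinear problem.}
Write \eqref{eq:duh} as $R=(1-\cR)^{-1}(R_0+F(R))$. Proposition \ref{prop:weighted} and $CML\le n^2$ give
\[
\|F(R)\|\le h^{\frac25}\e+h^{\frac25}\|R\|+n^2T\|R\|^2,
\]
together with the corresponding Lipschitz bound. The map is thus a contraction on the ball $\|R\|\le n^{10}\delta h$, and its fixed point satisfies $\|F(R)\|\le2n^{-8}\delta h$. (Without the seed, the same argument gives $\|R\|\le8n^6h^{2/5}\e$.) On $\cN$ we have
\[
(1-\cV)(\hat r-\rho)=\widehat{(\cR R)}_1-\cV\hat r+\widehat{F(R)}_1.
\]
Therefore
\begin{equation}\label{eq:close}
\|\hat r-\rho\|_\cN\le2n(n^{-5}+2n^{-8})\delta h\le n^{-3}\delta h.
\end{equation}

\underline{\bf Step III: The lower bounds.}
Let $t=t_\nu$ and
\[
Q=\{p:\ |\eta-\eta_*|\le5n,\ |\xi|\le\sigma^2T\}.
\]
On $Q$ we have $\hat f=\hat r$, $k\ge L$ and $\eta\ge T$. The linear evolution $\hat r_0$ of the seed is smaller than every power of $\nu$. Each $k$-section of $Q$ has length at least $\sigma^2$, and $|Q|\le1$. By Proposition \ref{prop:growth} and \eqref{eq:close},
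\[
\|\hat r\|_{L^2(Q)}\ge\|\hat r\|_{L^1(Q)}\gtrsim\sigma^2\delta h.
\]
This proves the first two lower bounds.

For the last one, take $\zeta(\eta)=\zeta_1((\eta-\eta_*)/n)$, where $\zeta_1\in C_c^\infty(-6,6)$ satisfies $0\le\zeta_1\le1$ and equals one on $[-5,5]$. The operator $\zeta(D_y)$ is bounded on $L^\infty$ uniformly in $\nu$. Evaluating at the origin gives
\[
\|\px u^2\|_{L^\infty}\gtrsim\operatorname{Re}\int\zeta(\eta)\frac{k^2}{|K|^2}\hat r\,dp.
\]
The region $|\xi|>\sigma^2T$ contributes $O(\|R\|/(t\sigma^2T))$, which is $o(\delta h/t)$. In the region $|\xi|\le\sigma^2T$ we have $k^2\approx\eta\,\eta_*t^{-2}$ and $\int\eta|K|^{-2}dk\approx\pi$, by \eqref{eq:pi}. Using Proposition \ref{prop:growth} and \eqref{eq:close} again, we obtain $t^2\|\px u^2\|_{L^\infty}\gtrsim\eta_*\delta h\ge\delta$.
\end{proof}

\section{Estimates of the linear part}\label{sec:3}

Write $\lg(\eta)=\log(2+1/|\eta|)$. Note that $\|\lg\cdot\,F^*\|_{L^1}\lesssim\|F\|$.

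\begin{Lem}
For $t\ge0$, $\eta\ne0$ and $k_0\in\R$,
\begin{gather}
\int\frac{|\eta|}{|K|^2}dk=\pi,\qquad\int\frac{\br{k-k_0}^{-2}}{|K|}dk\lesssim\frac{\log(2+t)}{\br t}\lg(\eta),\label{eq:pi}\\
\int\frac{k^2}{|K|^2}\frac{dk}{\br k^2}\lesssim\frac{\br\eta}{\br t^2},\qquad\int\Big(\frac{|k|}{|K|}+\frac{|p||k|}{|K|^2}\Big)\frac{dk}{\br k^2}\lesssim\frac{\br\eta}{\br t}.\label{eq:damp}
\end{gather}
\end{Lem}
\begin{proof}
We have $|K|^2=\br t^2\big((k-k_c)^2+d^2\big)$ with $k_c=\eta t/\br t^2$ and $d=|\eta|/\br t^2$. This gives \eqref{eq:pi}. The first bound in \eqref{eq:damp} follows from $\br t^2k^2\le2|K|^2+2\eta^2$. The second follows from the first, from \eqref{eq:pi} and from the Cauchy--Schwarz inequality.
\end{proof}

By \eqref{eq:damp} and Plancherel's theorem,
\begin{equation}\label{eq:E}
\cE_t(\omega,\theta)\lesssim\Big\|\sup_k\br\eta\br k^2e^{h\lambda(k)t}\big(|\hat f|+T\br k^{\frac13}|\hat g|\big)\Big\|_{L^1_\eta\cap L^2_\eta}.
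\end{equation}

Next, direct integration gives
\[
\Phi(t,s,p)\ge k^2(t-s)+\tfrac1{12}k^2(t-s)^3,\qquad\Phi(t,0,p)\ge\tfrac14\eta^2t.
\]
Consequently
\begin{equation}\label{eq:lam}
e^{2h\lambda(k)(t-s)}E\lesssim1,\qquad|k|m\le|k|(t-s)E^4\lesssim T|k|^{\frac13}E^2.
\end{equation}
With (A2), this shows that $[S(t,s)F](t,p)\lesssim E\,[F](s,p)$. Hence
\begin{equation}\label{eq:D}
[\cD F](t,p)\lesssim\int_{t_1}^tE(t,s,p)\,[F](s,p)\,ds.
\end{equation}

\begin{Lem}
Let $\gamma(s)\ge0$, $E=E(t,s,p)$ and $K=K_s(p)$. With all integrals taken over $s\in[0,t]$,
\begin{gather}
\int E\lesssim T|k|^{-\frac23},\qquad\int|k|E\lesssim\nu^{-\frac12},\label{eq:t1}\\
\int|K|E\gamma\lesssim\nu^{-\frac12}\|\gamma\|_{L^2},\qquad\int|K|E\lesssim T^2|k|^{-\frac13},\label{eq:t2}\\
\int\br k^{\frac13}E\gamma\lesssim\|\gamma\|_{L^1}+T^{\frac12}\|\gamma\|_{L^2}.\label{eq:t3}
\end{gather}
\end{Lem}
\begin{proof}
The bounds \eqref{eq:t1} follow from $\Phi\gtrsim k^2(t-s)^3$ and $\Phi\gtrsim k^2(t-s)^2$. Since $\partial_s\Phi=-|K|^2$, we have $\int|K|^2E\lesssim\nu^{-1}$, and \eqref{eq:t2} follows by Cauchy--Schwarz. Estimate \eqref{eq:t3} is trivial for $|k|\le1$. For $|k|\ge1$ it follows from \eqref{eq:t1} and Cauchy--Schwarz.
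\end{proof}

Finally, let $\cW(t,p)=\br p^4e^{h\lambda(k)t}$. From \eqref{eq:S}, \eqref{eq:lam} and $\br{1/k}^{-1}\le|k|$ we get
\begin{equation}\label{eq:UL}
\begin{gathered}
\cW|\hat f^\rL|\lesssim\br tb(t)|k|\br p^{-11},\\
\cW\big(|\hat f^\rL|+T|\hat g^\rL|\big)\lesssim\e\br p^{-10}E(t,0,p).
\end{gathered}
\end{equation}
We will also use
\begin{equation}\label{eq:decay}
|k|E(t,0,p)\lesssim\br p\br{ht}^{-\frac32},\qquad|\eta|E(t,0,p)\lesssim\br p\br{\nu t}^{-\frac12}.
\end{equation}

\section{Energy estimates in short time scale $t\le t_0=\nu^{-1/6}$}\label{sec:4}

\begin{proof}[Proof of Proposition \ref{prop:short}]
\underline{\bf Step I: $L^2$-estimate.}
Let
\[
V_m(f)=\big\|\br p^m|p||K|^{-2}\hat f\big\|_{L^1+L^2}.
\]
The operator $B(f,\cdot)$ is transport by a divergence-free field, and the numerator in \eqref{eq:B} is at most $|p'|\min\{|p|,|p''|\}$. Young's inequality and the commutator bound $|\br p^m-\br{p''}^m|\lesssim|p'|(\br{p'}^{m-1}+\br{p''}^{m-1})$ give, for $m=7,8$,
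\begin{gather*}
|(B(f,g)\,|\,g)_{H^m}|\lesssim V_m(f)\|g\|_{H^m}^2,\qquad\|B(f,g)\|_{H^m}\lesssim V_m(f)\|g\|_{H^{m+1}},\\
\|B(f,g)\|_{\dot H^{-1}}\lesssim V_m(f)\|g\|_{H^2}.
\end{gather*}
By \eqref{eq:damp} and \eqref{eq:UL}, we have $V_8(f^\rL)\lesssim b(t)$. On $[0,t_0]$ we also have
\[
\|f^\rL\|_{H^8}\lesssim\min\{h,\e\},\qquad\|g^\rL\|_{H^9}\lesssim\e_\theta.
\]

Define $N\ge0$ by
\[
N^2=\|r\|_{\dot H^{-1}}^2+\|r\|_{H^7}^2+t_0^2\|\vartheta\|_{H^8}^2,
\]
so that $\||p|^{-1}\br p^8\hat r\|_{L^2}\lesssim N$. The function $\Omega=|p|^2/|K|^2$ is homogeneous of degree zero and bounded by $C\br t^2$. Its mean on the unit circle is one, because $p\mapsto K$ preserves area. Hence $\|\Omega\br p^{-1}\|_{L^2(|p|\le\br t)}\lesssim\br tL^{1/2}$, while $\Omega\br p^{-1}\lesssim\br t$ for $|p|\ge\br t$. It follows that
\[
V_7(r)\lesssim\br tL^{\frac12}N,\qquad V_8(r)\le\big\|\br p^8|p||K|^{-2}\hat r\big\|_{L^2}\lesssim\br t^2N.
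\]

The diffusion terms have a good sign in these norms, and buoyancy contributes $\|\vartheta\|_{H^8}\le N/t_0$. Therefore
\[
\frac{dN}{dt}\lesssim\Big(t_0^{-1}+b+\br t^2N+hL^{\frac12}\br t+t_0\e_\theta\br t^2\Big)N+b\,\e.
\]
As long as $N\le h^{3/2}$, the integral of the bracket over $[0,t_0]$ is $O(L^{1/2})$, because $ht_0^2=1$. Also $\int_0^{t_0}b\lesssim hL$. By Gronwall's lemma and continuity,
\[
N\lesssim e^{CL^{1/2}}hL\,\e,\qquad\text{so that}\qquad N\le h^{0.99}\e\quad\text{on }[0,t_0].
\]

\underline{\bf Step II: Pointwise estimate.}
Young's inequality gives
\begin{gather*}
\|B(f,g)\|_{Y^6}\lesssim V_7(f)\|g\|_{Y^9},\\
\|B(f,g)\|_{Y^6}\lesssim\big\|\br p^6|p||K|^{-2}\hat f\big\|_{L^2}\|g\|_{H^7}.
\end{gather*}
We use the first bound when the second argument is $U^\rL$, and the second bound when it is $R$. For $f=f^\rL$ the $L^2$ factor is $O(h)$, by \eqref{eq:UL} and the inequality $|p||k|/|K|^2\le\Omega^{1/2}$. Moreover $\|r\|_{H^7}+T\|\vartheta\|_{H^7}\lesssim h^{-1/2}N$. With $\bar N=h^{0.99}\e$, we obtain
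\begin{align*}
\int_0^{t_0}\big(\|B(f,f)\|_{Y^6}&+T\|B(f,g)\|_{Y^6}\big)dt\\
&\lesssim hL\e+t_0^2L^{\frac12}\bar N\e+(t_0h+t_0^3\bar N)h^{-\frac12}\bar N\le h^{0.97}\e.
\end{align*}
Since $|k|m\le T\br p$ for $t\le t_0$, Duhamel's formula completes the proof.
\end{proof}

\section{Estimates of the nonlinear part in weighted norms}\label{sec:5}

\begin{proof}[Proof of Proposition \ref{prop:weighted}]
In each step we bound $[B](s,p)$ by a function of $(s,p)$ times a convolution in $\eta$. We then apply \eqref{eq:D} and Young's inequality in $\eta$.

\underline{\bf Step I: Estimate of $B(r,\tilde R)$.}
The numerator in \eqref{eq:B} is at most $|K||K'|$, and
\begin{equation}\label{eq:split}
\frac{\br k^2}{\br{k'}^2\br{k''}^2}\lesssim\br{k'}^{-2}+\br{k''}^{-2}.
\end{equation}
By (A1) and \eqref{eq:pi},
\[
[B(r,\tilde R)]\lesssim M\br k^{\frac13}|K|\,\gamma(s)\,\big((\lg\cdot\,R^*)*\tilde R^*\big)(\eta),\qquad\gamma(s)=\frac{w(s)\log(2+s)}{\br s}.
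\]
Here $\|\gamma\|_{L^2}\lesssim h^{1/2}L$ and $\|\gamma\|_{L^\infty}\lesssim hL$. We use the first bound of \eqref{eq:t2} for $|k|\le1$ and the second for $|k|\ge1$. In both cases $\int\br k^{1/3}|K|E\gamma\lesssim LT$, which proves \eqref{eq:quad}.

\underline{\bf Step II: Estimate of $B(f^\rL,R)$.}
By (A3), the weights at $p$ are bounded by the weights at $p''$ times $C\cW(s,p')$. We write the numerator as $\xi'k-k'\xi$ and use \eqref{eq:UL} and \eqref{eq:damp}. This gives
\[
[B(f^\rL,R)]\lesssim b(s)\Big(|k|+\frac{|\xi|}{\br s}\Big)\big(\br\cdot^{-2}*R^*\big)(\eta).
\]
The function $b$ is decreasing, so \eqref{eq:t1} and \eqref{eq:t2} yield
\begin{equation}\label{eq:tr}
\|\cD B(f^\rL,R)\|\lesssim\nu^{-\frac12}b(t_1)\|R\|\le(T\e_\omega+h^{\frac12}L^5)\|R\|.
\end{equation}

\underline{\bf Step III: Estimate of $B(r,U^\rL)$.}
By (A3),
\[
A(s,p)\br k^2\lesssim A(s,p')\br{k'}^2\cW(s,p'').
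\]
For $B_1$, the bounds \eqref{eq:UL} and \eqref{eq:decay} now give \eqref{eq:react}. For $B_2$ we use in addition $|k'|\le|K'|$ and \eqref{eq:pi}:
\[
[B_2(R)]\lesssim\br k^{\frac13}\gamma(s)\big((\lg\cdot\,R^*)*\br\cdot^{-2}\big)(\eta),\qquad\gamma(s)=\frac{\e\log(2+s)}{\br s\br{\nu s}^{1/2}}.
\]
By \eqref{eq:t3},
\[
\|\cD B_2(R)\|\lesssim\e(L^2+T^{\frac12})\|R\|\lesssim h^{\frac12}L^5\|R\|.
\]
Together with \eqref{eq:tr}, this proves \eqref{eq:transport}.

\underline{\bf Step IV: Estimate of $B(f^\rL,U^\rL)$.}
For $s\le T$, we bound the numerator by $|p'||p''|$. Then (A3), \eqref{eq:UL} and \eqref{eq:damp} give
\[
[B(f^\rL,U^\rL)]\lesssim\e\frac{b(s)}{w(s)}\br\eta^{-2},\qquad\int_{t_1}^T\frac bw\,ds\lesssim T\Big(\frac{\e_\omega}{\br{t_1}}+L\e_\theta\Big)\lesssim h^{\frac12}.
\]
For $s\ge T$ we have $w=1$, so $[U^\rL]\lesssim\e\br\eta^{-2}$. Step II, applied on $s\geq T$ with $U^\rL$ in place of $R$, bounds this part by $C\nu^{-1/2}b(T)\e\lesssim h^{1/2}L^5\e$. This proves \eqref{eq:source}.
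\end{proof}

\section{Estimates of the echo cascade}\label{sec:6}

We keep the notation of Section \ref{sec:data}.

\subsection{The echo kernel}
For $0<s<t\le t_\nu$ and $\eta\ne0$, let
\[
\ell=|\eta|\Big(\frac1s-\frac1t\Big),\qquad v=\frac{t_*}t,\qquad v'=\frac{t_*}s=v+\frac\ell{jn}.
\]
Note that $v'>v\ge\frac{10}{11}$. Define
\begin{gather*}
\xi_0(\tau)=\begin{cases}\ell\tau,&0\le\tau\le s,\\[1mm]\ell s\,\dfrac{t-\tau}{t-s},&s\le\tau\le t,\end{cases}\\
J(\tau)=\int_0^\tau\xi_0^2,\qquad e(\tau)=e^{-\mu J(\tau)-\nu(J(t)-J(\tau))},
\end{gather*}
and
\begin{equation}\label{eq:kernel}
\cK(t,s,\eta)=\pi a_0\varsigma\,s\,\ell^2\varphi(\ell)\Big(\frac1s\int_0^se(\tau)d\tau-\frac1{t-s}\int_s^te(\tau)d\tau\Big).
\end{equation}

\begin{Lem}\label{lem:kernel}
We have $\cK=(1+O(n^{-2}))\,\eta_*t_*^{-6}s^3t\,\varpi(\ell)\ge0$. For fixed $t$ and $\eta$,
\begin{equation}\label{eq:meas}
\cK\,ds=(1+O(n^{-2}))\frac{\varpi(\ell)\,d\ell}{j\,v\,v'^5}
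\end{equation}
as measures.
\end{Lem}
\begin{proof}
On the support of $\varphi$ we have $\nu J(t)\le4\nu t^3\lesssim n^{-2}$. For $\tau\le s\le\tau'$, the mean value theorem gives
\[
e(\tau)-e(\tau')=(1+O(n^{-2}))(\mu-\nu)\big(J(\tau')-J(\tau)\big),
\]
where $J(\tau')\ge J(\tau)$. The average of $J$ over $[0,s]$ is $\frac1{12}\ell^2s^3$. Its average over $[s,t]$ is $\frac13\ell^2s^3+\frac14\ell^2s^2(t-s)$. The difference of the two is $\frac14\ell^2s^2t$. The first claim now follows from the choice of $a_0$, and the second from $|ds|=s^2d\ell/|\eta|$.
\end{proof}

\subsection{The weight}
\begin{Lem}\label{lem:A}
The weight \eqref{eq:A} is admissible with $M=2n^{2/3}$, and $|\partial_\eta\log A|\le h^{1/2}$. If $C_1$ is large enough, then for all $t\le t_\nu$ and $\eta\neq0$,
\begin{equation}\label{eq:schur}
\int_0^t\cK(t,s,\eta)\frac{A(t,\eta)}{A(s,\eta)}\,ds\le1-\frac1n.
\end{equation}
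\end{Lem}
\begin{proof}
Each term of \eqref{eq:A} is nonincreasing in $t$, which gives (A2). The Lipschitz constant of $\log A$ in $\eta$ is $O(n^3/\eta_*)$, and $A(t,0)=1/\tilde w\le1/w$. This gives (A3), since $|\eta'|\le1$ on the support of $\hat U^\rL$.

Next, $\log(\tilde wA)$ is the sum of the last term of \eqref{eq:A} and of
\[
\bar j\,\big(\Psi_\nu-\Psi(t)+\log\tilde w(t)\big).
\]
The bracket is nonnegative: if $\tilde w(t)<1$, then $t<t_*/2$ and $\Psi(t)\le C_1$, whereas $\Psi_\nu\approx n\gg L$. Both $\bar j$ and $\min\{1,n^2\dist(j,\mathbb Z)\}$ are subadditive functions of $\eta\in\R$. Hence $\tilde wA$ is submultiplicative, and (A1) follows from $\tilde w\le2n^{2/3}w$.

For \eqref{eq:schur} we use \eqref{eq:meas} and $A(t,\eta)\le A(s,\eta)$, and distinguish four cases.

$\bullet$ Case 1: $\dist(j,\mathbb Z)\ge n^{-2}$. Let $X=1/(jvv')$. Then $n(t-s)/t_*=\ell X\ge X$, so $A(t,\eta)/A(s,\eta)\le e^{-2X}$. The integral is at most
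\[
(1+o(1))\big(\tfrac{11}{10}\big)^4\sup_{X>0}Xe^{-2X}<\tfrac12.
\]

$\bullet$ Case 2: $j\le n^{-2}$. Then $v'\ge1/(jn)$, and the integral is at most $2j^4n^5\le2n^{-3}$.

$\bullet$ Case 3: $j\ge2-n^{-2}$. The integral is at most $(1+o(1))\frac12(\frac{11}{10})^6<0.9$.

$\bullet$ Case 4: $|j-1|\le n^{-2}$. If $v\ge2$, the integral is less than $\frac12$. If $v\le2$, then $v'\le3$, and since $\beta$ is Lipschitz,
\[
\bar j\big(\Psi(t)-\Psi(s)\big)\ge\ell\beta(v)+\frac{C_1-C}n,
\]
where $C$ does not depend on $C_1$ once $n$ is large. By \eqref{eq:beta}, the integral is at most
\[
\Big(1+\frac Cn\Big)e^{-C_1/n}\,v^{-6}\int\varpi(\ell)e^{-\beta(v)\ell}d\ell\le\Big(1+\frac Cn\Big)e^{-C_1/n}.
\]
This is at most $1-1/n$ if $C_1$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:red}}
For $(t,p)\in\cN$ define
\[
\cV\rho(t,p)=\int_0^t\cK(t,s,\eta)\int\mathbf 1_\cN(s,p')\frac{|\eta'|}{\pi|K_s(p')|^2}\,\chi(\eta-\eta')\,\rho(s,p')\,dp'\,ds.
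\]
On $\cN$ we have $|k-\eta/t|\le\sigma$. Thus, if $(t,p),(s,p')\in\cN$ and $|\eta''|\le1$, then
\begin{equation}\label{eq:geom}
k''=-\sgn(\eta)\ell+O(\sigma),\qquad k(t-s)=\sgn(\eta)\ell s+O(\sigma T).
\end{equation}
If also $\cK\ne0$, then $\ell\ge1$, and so
\begin{equation}\label{eq:step}
|k'|\ge|\eta|/t+\ell-2\sigma\ge|k|+\tfrac12.
\end{equation}
In particular $\br k\le\br{k'}$. Now Lemma \ref{lem:A}, \eqref{eq:pi} and $\int\chi=1$ show that the norm of $\cV$ is at most $(1-\frac1n)e^{h^{1/2}}\le1-\frac1{2n}$.

On the support of the seed we have $A(0,\eta)\lesssim e^{\Psi_\nu}$ and $|k|\le2n$. Hence $\|R_0\|\lesssim n^{7/3}\delta h$, and so $\|R_0\|\le n^3\delta h$.

\underline{\bf Step I: The non-resonant part.}
By \eqref{eq:transport}, the term $\cD B_2$ has norm at most $h^{2/5}\|R\|$. In $B_1$ we use \eqref{eq:react}, which remains valid when $\hat r$ is restricted to any set. There are three ways in which $(s,p')$ can lie outside $\cN$.
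\begin{itemize}
\item If $s<\sigma T$, then \eqref{eq:pi} and \eqref{eq:t3} bound the contribution by $C\e T\sigma^{1/2}\|R\|$.
\item If $|k'|>\sigma^{-1}$, then $|k|\ge\frac12\sigma^{-1}$, because $|k''|\le2$. By \eqref{eq:t1}, the contribution is at most $C\e T\sigma^{1/3}\|R\|$.
\item If $|k'|\le\sigma^{-1}$ and $|\xi'|>\sigma^2T$, then the integral over such $k'$ satisfies
\[
\int\frac{|\eta'|}{|K'|^2}dk'\le\int\frac{|\xi'|+|k'|s}{\xi'^2}dk'\le4\sigma^{-3}h.
\]
By \eqref{eq:t3}, the contribution is at most $C\e T\sigma^{-3}h\|R\|$.
\end{itemize}
Since $\e T\approx n^{13/3}$ and $\sigma^{1/3}=n^{-20}$, all these terms are $o(n^{-15})\|R\|$. The remaining part, where $(s,p')\in\cN$, has norm at most $C\e T\|\hat r\|_\cN$, by \eqref{eq:react}, \eqref{eq:pi} and \eqref{eq:t3}. This proves the first estimate of the proposition.

\underline{\bf Step II: The resonant part.}
By \eqref{eq:S}, the first component of this remaining part is
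\[
\int_0^t\!\!\int\mathbf 1_\cN(s,p')\frac{\eta'}{|K'|^2}\,\hat r(s,p')\,\mathcal I\,dp'\,ds,
\]
where
\[
\mathcal I=ik''\Big[k''e^{-\nu\Phi(t,s,p)}m(s,0,p'')+k\,m(t,s,p)e^{-\mu\Phi(s,0,p'')}\Big]\hat\theta_{\rm b}(p'').
\]
Let $(t,p)\in\cN$. By \eqref{eq:geom}, both $\mathcal I$ and $\cK\chi(\eta'')$ vanish unless $\frac12\le\ell\le3$. In this range $|\eta|\ge\ell s\gg1$, so $\eta$ and $\eta'$ have the same sign. Moreover,
\begin{align*}
|K_\tau(p'')|&=\xi_0(\tau)+O(\sigma T)\quad\text{on }[0,s],\\
|K_\tau(p)|&=\xi_0(\tau)+O(\sigma T)\quad\text{on }[s,t].
\end{align*}
Since $\nu T^3=1$, replacing these quantities by $\xi_0$ changes every exponent in $\mathcal I$ by $O(\sigma)$. Using \eqref{eq:geom} once more, we find that the square bracket equals
\[
k''s\Big(\frac1s\int_0^se-\frac1{t-s}\int_s^te\Big)+O(\sigma T).
\]
Also $i\hat\theta_{\rm b}(p'')=a_0\varsigma\sgn(\eta)\big(\varphi(\ell)+O(\sigma)\big)\chi(\eta'')$. Comparing with \eqref{eq:kernel}, we obtain
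\[
\mathcal I=\frac{\sgn\eta}\pi\,\cK(t,s,\eta)\chi(\eta'')+O(\sigma a_0T)\chi(\eta'').
\]
The main term produces $\cV\hat r$. In the error term, $A(t,\eta)\br k^2\lesssim A(s,\eta')\br{k'}^2$. Its $\|\cdot\|_\cN$ norm is therefore at most $C\sigma a_0T^2\|R\|=o(n^{-15})\|R\|$. This proves the second estimate. \qed

\subsection{Proof of Proposition \ref{prop:growth}}
By \eqref{eq:S},
\[
\hat r_0=\delta h^2e^{-\Psi_\nu}\,|k|\,m(t,0,p)\,\varphi_0(|k|/n)\,\chi(\eta-\sgn(k)\eta_*)\ge0.
\]
Since $\cV$ preserves positivity, $\rho=\sum_{i\ge0}\cV^i\hat r_0\ge0$. By \eqref{eq:step}, the terms with $i>4n$ vanish. Thus $\rho$ is supported in $\big||\eta|-\eta_*\big|\le4n+1$.

For $\frac{10}{11}\le v=t_*/t\le\frac32$, let
\[
Z(t)=\int_{|\eta-\eta_*|\le5n}\ \inf_{k:\,(t,k,\eta)\in\cN}\rho(t,k,\eta)\,d\eta.
\]
For the frequencies that occur here, $k=nv+o(1)$ and $\nu\Phi(t,0,p)\lesssim\nu t_*\eta_*^2=1$. Hence $\varphi_0(k/n)=1$ and $k\,m(t,0,p)\gtrsim\eta_*\ge T$. Since $\rho\ge\hat r_0$, there is $c>0$ such that
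\begin{equation}\label{eq:z0}
Z(t)\ge z_0:=c\,\delta h\,e^{-\Psi_\nu}\qquad\big(\tfrac{10}{11}\le v\le\tfrac32\big).
\end{equation}

For $s\ge t_*/2$ and $|\eta'-\eta_*|\le5n$, we have
\[
\int\mathbf 1_\cN\frac{|\eta'|}{\pi|K'|^2}dk'\ge1-\frac{Cn}{\sigma^2T}\ge1-h^{\frac12}.
\]
For such $s$, changing $\eta$ by at most $5n$ changes $\varpi(\ell)$ by at most $h^{1/2}$. We integrate the inequality $\rho\ge\cV\rho$ in $\eta$, and use Lemma \ref{lem:kernel} and the support of $\rho$. For $v<1$ this gives
\begin{equation}\label{eq:renew}
Z(t)\ge\Big(1-\frac Cn\Big)v^{-6}\int_1^2\big(\varpi(\ell)-h^{\frac12}\big)_+\,Z\Big(\frac{t_*}{v+\ell/n}\Big)d\ell.
\end{equation}

Let $\psi(v)=\int_v^{3/2}(n\beta-C_1)\,dv'$. We claim that $Z(t)\ge z_0e^{\psi(v)}$. For $1\le v\le\frac32$ this follows from \eqref{eq:z0}, because $\psi\le0$ there. For $v<1$ we argue by induction, decreasing $v$ in steps of length $1/n$. We have
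\[
\psi(v+\ell/n)-\psi(v)\ge-\ell\beta(v)+\frac{C_1-C}n.
\]
So \eqref{eq:renew}, the induction hypothesis and \eqref{eq:beta} give
\[
Z(t)\ge\Big(1-\frac Cn\Big)e^{C_1/n}z_0e^{\psi(v)}\ge z_0e^{\psi(v)},
\]
provided that $C_1$ is large. We fix $C_1$ so that this step and Lemma \ref{lem:A} both hold. Finally, $\psi(\frac{10}{11})\ge\Psi_\nu-4C_1$, and therefore $Z(t_\nu)\gtrsim\delta h$. \qed

\section{The case of equal diffusivities}\label{sec:7}

When $\nu=\mu$, the function $e$ in \eqref{eq:kernel} is constant and $\cK=0$. Behind this cancellation is the unknown $q=\omega+\py\theta$. Combinations of vorticity and temperature that remove the buoyancy term are a familiar device, see \cite{HKR}, and a related one is used for the linear part in \cite{CJLM}.

\begin{proof}[Proof of Theorem \ref{thm:one}]
Differentiate the temperature equation in $y$ and add the result to the vorticity equation. This gives
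\[
(\pt+y\px+u\cdot\nabla-\nu\Delta)q=-\py u\cdot\nabla\theta.
\]
With $\nabla^\perp=(-\py,\px)$, we have
\begin{gather*}
u=\nabla^\perp\Delta^{-1}(q-\py\theta),\\
\py u=\tilde u-\nabla^\perp\theta,\qquad\tilde u:=\nabla^\perp\Delta^{-1}(\py q+\px^2\theta).
\end{gather*}
Since $\nabla^\perp\theta\cdot\nabla\theta=0$, the right side of the equation for $q$ is $-\tilde u\cdot\nabla\theta$. Thus $(q,\theta)$ solves a system with no linear coupling, and all its nonlinear terms are in divergence form.

We pass to the frame of the shear and put $P=|\hat q|+\br k|\hat g|$. The formulas above give
\[
\br k|\hat u^1|+|\hat{\tilde u}^1|\lesssim\Big(1+\frac1{|K|}\Big)P,\qquad\br k|\hat u^2|+|\hat{\tilde u}^2|\lesssim\frac{1+|k|}{|K|}P.
\]
The Fourier transforms of the forcing terms for $q$ and for $\br{D_x}g$ are therefore bounded by
\[
C\int\Big(\frac{|K|}{|K'|}+|k|+|\xi|\frac{|k'|}{|K'|}\Big)P(p')P(p'')\,dp'.
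\]
In the equation for $\br{D_x}g$, the factor $P(p'')$ may be replaced by $\br{k''}|\hat g(p'')|$. Define
\[
\|F\|_\sharp=\Big\|\sup_{t\ge0,\,k}\br k^2\br\eta^2e^{2h\lambda(k)t}|\hat F|\Big\|_{L^1_\eta\cap L^2_\eta},\qquad X=\|q\|_\sharp+\|\br{D_x}g\|_\sharp.
\]
We apply Duhamel's formula with \eqref{eq:lam} and \eqref{eq:split}. Each of the three terms in the bracket then costs a factor $C\nu^{-1/2}$.
\begin{itemize}
\item For the first term, use \eqref{eq:pi} and then \eqref{eq:t2} with $\gamma=\log(2+s)/\br s$.
\item For the second term, use \eqref{eq:t1}.
\item For the third term, fix $p'$ and use \eqref{eq:t2} with $\gamma=|k'|/|K_s(p')|$, for which $\|\gamma\|_{L^2}^2\le\pi$. Then integrate in $k'$.
\end{itemize}
It follows that
\[
X\lesssim\e_\omega+\e_\theta+\nu^{-\frac12}X^2,\qquad\|\br{D_x}g\|_\sharp\lesssim\e_\theta+\nu^{-\frac12}X\|\br{D_x}g\|_\sharp,
\]
and the same bilinear bounds apply to differences. If $\e_\omega+\e_\theta\le c\nu^{1/2}$ with $c$ small, the contraction principle gives a global solution with $X\lesssim\e_\omega+\e_\theta$ and $\|\br{D_x}g\|_\sharp\lesssim\e_\theta$. Finally,
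\[
|\hat f|\le|\hat q|+(|\eta|+|k|t)|\hat g|,\qquad|k|t\le T\br ke^{h\lambda(k)t}.
\]
By \eqref{eq:E}, we conclude that $\cE_t(\omega,\theta)\lesssim\e_\omega+T\e_\theta=\e$.
\end{proof}

\end{document}
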